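\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\ov}{\overline}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cI}{\mathcal{I}_0}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dirac}{\boldsymbol{\delta}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Scattering for the Zakharov system in dimension $d=3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

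\begin{abstract}
Global well-posedness and scattering are proved for the three-dimensional Zakharov system in translation-invariant Sobolev spaces, without symmetry, angular regularity or spatial weights. The Schr\"odinger data are small in $H^{s_0}$ for some $s_0>0$. The wave data may be of any size, and are subject to a logarithmic condition at frequency zero. The range of exponents includes the energy regularity.
\end{abstract}
\maketitle

\section{Introduction}

In the scalar model of Zakharov \cite{Z} for Langmuir waves in a plasma, the envelope $u:\R^{1+d}\to\mathbb C$ of the electric field and the fluctuation $v:\R^{1+d}\to\R$ of the ion density satisfy
\begin{equation}\label{eq:Z}
 i\p_tu+\Delta u=vu,\qquad (\p_t^2-\Delta)v=\Delta|u|^2 .
\end{equation}
The flow conserves $\|u\|_{L^2}$ and the energy
\[
 \int_{\R^d}\tfrac12|\nabla u|^2+\tfrac14\big||\nabla|^{-1}\p_tv\big|^2+\tfrac14v^2+\tfrac12v|u|^2\,dx .
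\]
We prescribe data
\begin{equation}\label{eq:data}
 u(0)=f\in H^s,\qquad (v,|\nabla|^{-1}\p_tv)(0)=(g_0,g_1)\in H^\ell\times H^\ell ,
\end{equation}
so that the energy space corresponds to $(s,\ell)=(1,0)$.

For $d\ge4$, Candy, Herr and Nakanishi \cite{CHN} determined the range of $(s,\ell)$ in which this problem is locally well-posed with an analytic flow. In that whole range they proved scattering for arbitrary wave data and $f$ small in $H^{\frac{d-3}2}$ \cite[Theorem 1.2]{CHN}; see \cite{BGHN} for earlier results. For $d=4$, global existence \cite{CHN2} and scattering \cite{CN} are now known below the ground state.

In the physical dimension $d=3$ the local theory is well developed \cite{BC,GTV,BH,CW,S}, and solutions that are small in the energy space are global \cite{BC}. Scattering has been proved for small radial data \cite{GN}, for small data with one angular derivative \cite{GLNW} or more than $\frac34$ of one \cite{G}, and for small data in weighted spaces \cite{HPS}. Each of these hypotheses singles out a point of $\R^3$. Candy and Nakanishi \cite[Section 1]{CN} record it as an open problem to prove small data scattering for $d=3$ in the energy space, or in any translation-invariant space; see also \cite{GN2}.

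The purpose of this paper is to extend \cite[Theorem 1.2]{CHN} to $d=3$, and so to answer the second of these questions. Let
\begin{equation}\label{eq:range}
 \ell>-\tfrac12,\qquad \max\big\{\ell,\tfrac\ell2+\tfrac14\big\}<s\le\ell+1 .
\end{equation}
Apart from the edge $s=\ell$, this is the region of local well-posedness in \cite{BH}. For $m\ge0$ define $H^\ell_m(\R^3)$ by
\[
 \|g\|_{H^\ell_m}=\|\varpi(|\xi|)\widehat g(\xi)\|_{L^2},\qquad \varpi(r)=\lr r^\ell\log^m(e+r^{-1}).
\]
This space is invariant under translations and differs from $H^\ell$ only at frequency zero. It contains $H^\ell\cap\dot H^{-\sigma}$ for every $\sigma>0$, and $H^\ell\cap L^p$ for every $1\le p<2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $m>0$ with the following property. Let $d=3$, let $(s,\ell)$ satisfy \eqref{eq:range}, and let $0<s_0\le s$. For every $(g_0,g_1)\in H^\ell_m\times H^\ell_m$ there is $\epsilon_0>0$ such that, for all $f\in H^s$ with $\|f\|_{H^{s_0}}\le\epsilon_0$, the problem \eqref{eq:Z}, \eqref{eq:data} has a global solution
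\[
 u\in C(\R,H^s),\qquad (v,|\nabla|^{-1}\p_tv)\in C(\R,H^\ell_m\times H^\ell_m).
\]
It is unique among solutions with $u\in Y^{s_0}$ locally in time, depends real-analytically on the data, and scatters in $H^s\times H^\ell_m\times H^\ell_m$ as $t\to\pm\infty$. For $(g_0,g_1)$ in a small ball about the origin, $\epsilon_0$ is uniform.
\end{theorem}

The space $Y^{s_0}$ is defined in Subsection \ref{ss:spaces}. Solutions are mild solutions of the first order system \eqref{eq:Z1}. In the energy class uniqueness is unconditional \cite{MN}, so we obtain the following statement about the solutions of \cite{BC}.

\begin{corollary}
Let $d=3$. Every finite energy solution of \eqref{eq:Z} whose data are sufficiently small in $H^1\times H^0_m\times H^0_m$ scatters in that space, and hence in the energy space.
\end{corollary}

We do not reach $m=0$. Scattering for all small data in the energy space thus remains open, and Theorem \ref{thm:main} does not contain the results of \cite{GN,GLNW,G}, which need no condition at frequency zero. We also do not reach the corner $(s,\ell)=(0,-\frac12)$, the analogue of the endpoint in \cite{CHN}.

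Let us explain the difficulty. For $d\ge4$ the wave is a potential in $L^\infty_tL^{d/2}_x$, to which the endpoint Strichartz estimate applies. For $d=3$ no Strichartz norm of the wave can play this role. The first Picard iterate is nevertheless bounded, since the computation in Lemma \ref{lem:LW} gives
\[
 \Big\|\int_\R e^{it|\nabla|}\big(e^{it\Delta}f\,\ov{e^{it\Delta}h}\big)dt\Big\|_{L^2}\ls\|f\|_{L^2}\|h\|_{L^2}.
\]
This bound relies on cancellation, and it is scale invariant near the set $\cP$ of resonant interactions in which the three waves travel along one line. It leaves no room for an iteration.

We create room by eliminating the wave. This leads to a quadrilinear form in Schr\"odinger waves, in which a wave is emitted at a time $t'$ and absorbed at a time $t$. We decompose it according to $R\approx t-t'$ and the distance $\delta$ to $\cP$. The key observation is that each piece gains a power of $\min\{R\delta^2,(R\delta^2)^{-1}\}$. For large $R\delta^2$ the gain comes from a planar Radon transform with non-vanishing rotational curvature. It pays for the logarithms lost in passing from free solutions to functions of bounded quadratic variation. A second gain, for waves concentrated at scales below $\delta$, allows us to sum over $\delta$.

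Several tools are borrowed. The space $Y$ is a continuous version of the one used on tori by Herr, Tataru and Tzvetkov \cite{HTT}, and rests on the $V^2$ theory of \cite{KoT,HHK}; another refinement of $V^2$ appears in \cite{B}. Lemma \ref{lem:LW} is a nonlinear Loomis--Whitney inequality \cite{BCW}. Such inequalities entered the local theory of \eqref{eq:Z} in \cite{BHHT,BH}, and Radon transforms were used for bilinear estimates in \cite{PV}. The Whitney decomposition is modelled on \cite{TVV}. Treating a large free wave as a potential follows \cite{BGHN,CHN}. Recently Bejenaru, Borges and Chan \cite{BBC} used trilinear restriction theory to treat a quadratic Schr\"odinger equation in $\R^3$ in translation-invariant spaces. Their argument is based on the linear independence of the three directions of propagation, which fails here on $\cP$.

\subsection{Outline of the paper}
Section \ref{sec:not} introduces the function spaces and proves two localised estimates. Section \ref{sec:bil} bounds products of Schr\"odinger waves near the cone, and Section \ref{sec:decay} proves the decay in $R\delta^2$. These results are combined into the quadrilinear estimate in Section \ref{sec:quad}. Solutions are constructed in Section \ref{sec:wp}, and higher regularity is treated in Section \ref{sec:pers}. Section \ref{sec:proof} completes the proof of Theorem \ref{thm:main}.

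\section{Notation and Preliminaries}\label{sec:not}

From now on $d=3$. With $V=v-i|\nabla|^{-1}\p_tv$ and $g=g_0-ig_1$, the problem becomes
\begin{equation}\label{eq:Z1}
 i\p_tu+\Delta u=\Re(V)u,\qquad i\p_tV+|\nabla|V=-|\nabla||u|^2,\qquad (u,V)(0)=(f,g).
\end{equation}
The letter $C$ denotes absolute constants which may change from line to line. We write $A\ll B$ if $A/B$ is at most a sufficiently small absolute constant. Powers of $2\pi$ are suppressed, and $\dirac$ is the Dirac measure.

\subsection{Fourier multipliers and free solutions}
Spatial and space-time Fourier transforms are written $\widehat u$ and $\widetilde u$. Fix an even smooth $\varphi_0$ which equals $1$ on $[-1,1]$ and is supported in $(-2,2)$, and put $\varphi=\varphi_0-\varphi_0(2\,\cdot)$. For $k\in2^\Z$ let $\dot P_k=\varphi(|\nabla|/k)$. Let $P_1=\varphi_0(|\nabla|)$, let $P_\lambda=\dot P_\lambda$ for $1<\lambda\in2^\N$, and write $u_\lambda=P_\lambda u$. A function has \emph{frequency} $\lambda$ if its spatial Fourier support lies in the support of the symbol of $P_\lambda$. The multiplier $C_{\le\mu}$ has symbol $\varphi_0((\tau+|\xi|^2)/\mu)$. We set $C_{>\mu}=I-C_{\le\mu}$ and $C_\mu=C_{\le\mu}-C_{\le\mu/2}$.

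The \emph{modulation} is $|\tau+|\xi|^2|$ for Schr\"odinger waves and $|\tau+|\xi||$ for waves. A function $U\in L^2_{t,x}$ of modulation $\ls\mu$ is a superposition of modulated free solutions:
\begin{equation}\label{eq:sup}
 U=\int_{|\alpha|\ls\mu}e^{it\alpha}e^{it\Delta}f_\alpha\,d\alpha,\qquad\int\|f_\alpha\|_{L^2}\,d\alpha\ls\mu^{\frac12}\|U\|_{L^2_{t,x}} .
\end{equation}
The same holds for waves, with $e^{-it|\nabla|}$.

We use the Strichartz estimates \cite{KT}
\[
 \|e^{it\Delta}f\|_{L^q_tL^r_x}\ls\|f\|_{L^2}\quad\big(\tfrac2q+\tfrac3r=\tfrac32,\ q\ge2\big),\qquad\|e^{\pm it|\nabla|}\dot P_kg\|_{L^4_{t,x}}\ls k^{\frac12}\|g\|_{L^2},
\]
and three further standard facts.
\begin{itemize}
\item[(F1)] If $\widehat f$ is supported in a slab of thickness $h$, then $\|e^{it\Delta}f\|_{L^4_{t,x}}\ls h^{1/4}\|f\|_{L^2}$. This follows from Bernstein's inequality across the slab and the planar Strichartz estimate.
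\item[(F2)] Take two free solutions, of either type, with $L^2$-normalised data whose Fourier supports lie in boxes with an axis $e$ and cross-section $O(r)\times O(r)$. If on these boxes the $e$-components of the group velocities differ by $\gtrsim k$, then the product has $L^2_{t,x}$ norm $\ls rk^{-1/2}$. In one dimension the bound is $k^{-1/2}$.
\item[(F3)] For $a\in C^\infty_0(\R^3\setminus\{0\})$, the kernel of $e^{\pm it|\nabla|}a(D/k)$ is $O\big(k^3\lr{kt}^{-1}\lr{k(|x|-|t|)}^{-2}\big)$.
\end{itemize}

\subsection{Function spaces}\label{ss:spaces}
For $u:\R\to L^2$ put $u^\flat(t,\xi)=e^{it|\xi|^2}\widehat u(t,\xi)$. For a finite set $\mathcal T\subset\R$ let
\[
 A_{u,\mathcal T}(\xi)=\max_{t_0<\dots<t_n\text{ in }\mathcal T}\Big(|u^\flat(t_0,\xi)|^2+\sum_{j=1}^n|u^\flat(t_j,\xi)-u^\flat(t_{j-1},\xi)|^2\Big)^{\frac12}.
\]
These functions increase with $\mathcal T$. Let $A_u$ be their essential supremum, and define the Banach spaces $Y^s$ and $Y=Y^0$ by
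\[
 \|u\|_{Y^s}=\|\lr\xi^sA_u\|_{L^2}=\sup_{\mathcal T}\|\lr\xi^sA_{u,\mathcal T}\|_{L^2}.
\]
Clearly $\|e^{it\Delta}f\|_{Y^s}=\|f\|_{H^s}$ and $A_{b(D)u}=|b|A_u$. In particular, the squared norm is additive over disjoint sets of frequencies. The operators $C_{\le\mu}$, and multiplication by $\ind_J(t)$ for an interval $J$, are uniformly bounded on $Y^s$.

The $Y$ norm dominates the $V^2(\R;L^2)$ norm of $e^{-it\Delta}u$. Hence $e^{-it\Delta}u(t)$ converges as $t\to\pm\infty$, and the following facts from \cite[Section 2]{HHK} apply. First,
\begin{equation}\label{eq:mod}
 \|C_{>\mu}u\|_{L^2_{t,x}}\ls\mu^{-\frac12}\|u\|_Y .
\end{equation}
Second, outside a countable set of times,
\begin{equation}\label{eq:steps}
 u=\sum_{n\ge0}u^n,\qquad u^n=\sum_{j=1}^{O(4^n)}\ind_{J_{n,j}}(t)\,e^{it\Delta}f_{n,j},\qquad\|f_{n,j}\|_{L^2}\ls2^{-n}\|u\|_Y .
\end{equation}
Here the intervals $J_{n,j}$ are disjoint for each $n$, and $\widehat f_{n,j}$ vanishes outside the spatial Fourier support of $u$. Consequently every weighted $L^q_tL^r_x$ estimate for free solutions with $q>2$ extends to $Y$.

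Finally, for $u\in Y$,
\begin{equation}\label{eq:tail}
 \big\|\ind_{[T,\infty)}\big(u-e^{i(t-T)\Delta}u(T)\big)\big\|_Y\to0\qquad(T\to\infty).
\end{equation}
Otherwise there would be infinitely many successive finite sets of times, each contributing a fixed amount to $\|u\|_Y^2$.

\subsection{The Duhamel formula}
Let $\cI[G](t)=-i\int_0^te^{i(t-t')\Delta}G(t')\,dt'$.

\begin{lemma}\label{lem:energy}
Let $G\in L^1_{t,loc}L^2_x$ have frequency $\lambda$ and vanish for $t<0$. Then $\|\cI[G]\|_Y\ls\sup|\int G\ov w\,dx\,dt|$, where $w$ ranges over functions of frequency $\lambda$ with compact support in time and $\|w\|_Y\le1$.
\end{lemma}
\begin{proof}
Let $u=\cI[G]$ and fix $\mathcal T\subset[0,\infty)$. Choose maximising times $t_j(\xi)$ measurably from the finitely many possibilities, and put $t_{-1}=0$. Let $w^\flat(\cdot,\xi)$ equal $u^\flat(t_j,\xi)-u^\flat(t_{j-1},\xi)$ on $[t_{j-1},t_j)$ and vanish elsewhere. Then $\|A_{u,\mathcal T}\|_{L^2}^2=|\int G\ov w|$. The quadratic variation of a step function is controlled by the $\ell^2$ norm of its values, so $A_w\ls A_{u,\mathcal T}$.
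\end{proof}

\subsection{Two localised estimates}
Fix a Schwartz function $0\le\psi\not\equiv0$ on $\R^4$ with Fourier support in the unit ball. Given $0<\delta\le k$, a dyadic $L\ge\delta^{-2}$, a unit vector $e$ and $\xi_0\in\R^3$, define
\[
 \psi_q(t,x)=\psi\Big(\Big(\frac tL,\frac{(x-2t\xi_0)\cdot e}{kL},\frac{(x-2t\xi_0)^\perp}{\delta L}\Big)-q\Big),\qquad q\in\R^4,
\]
where $\perp$ denotes projection onto $e^\perp$. The Fourier support of $\psi_q$ lies in the box
\begin{equation}\label{eq:box}
 |\tau'+2\xi_0\cdot\zeta'|\le L^{-1},\qquad|\zeta'\cdot e|\le(kL)^{-1},\qquad|\zeta'^\perp|\le(\delta L)^{-1}.
\end{equation}
Write $u^{[1/L]}=C_{\le1/L}u$, and $u^{[\mu]}=C_\mu u$ for dyadic $\mu>1/L$.

\begin{lemma}\label{lem:flux}
Let $u,w\in Y$, and suppose that $(\xi-\eta)\cdot e\gtrsim k$ for all $\xi$ and $\eta$ in their respective spatial Fourier supports. Then for all dyadic $\mu_1,\mu_2\ge1/L$,
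\[
 \mu_1\mu_2\int\|\psi_qu^{[\mu_1]}\|_{L^2_{t,x}}^2\|\psi_qw^{[\mu_2]}\|_{L^2_{t,x}}^2\,dq\ls\log^4(2+\delta^2L)\|u\|_Y^2\|w\|_Y^2 .
\]
\end{lemma}
\begin{proof}
We always have $\mu\|\psi_qw^{[\mu]}\|_{L^2}^2\ls\|w\|_Y^2$, by \eqref{eq:mod} or by the $L^\infty_tL^2_x$ bound. If $\mu>1/L$, then \eqref{eq:mod} also gives $\mu\int\|\psi_qu^{[\mu]}\|_{L^2}^2dq\ls\|u\|_Y^2$. This settles every case except $\mu_1=\mu_2=1/L$. It therefore suffices to bound, for general $u,w\in Y$,
\[
 E(u,w)^2=L^{-2}\int\|\psi_qu\|_{L^2}^2\|\psi_qw\|_{L^2}^2\,dq=L^{-2}\iint\Phi(z-z')|u(z)|^2|w(z')|^2\,dz\,dz'.
\]
Here $\Phi$ is a Schwartz function of the rescaled variables, and $\|\Phi\|_{L^1}\approx k\delta^2L^4$. By \eqref{eq:box} and almost orthogonality, we may assume that both Fourier supports lie in slabs of thickness $(kL)^{-1}$ normal to $e$.

For free solutions with data $f$ and $h$ we have $E\ls\|f\|_{L^2}\|h\|_{L^2}$. To see this, drop the decay of $\Phi$ in the directions of $e^\perp$, use Plancherel in those directions, and apply the one-dimensional form of (F2) for each shift in $(t,x\cdot e)$. The shifts have total weight $kL^2$, and each contributes $k^{-1}$.

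Now normalise $u$ and $w$ and use \eqref{eq:steps}. Summing over the steps gives $E(u^n,w^{n'})\ls1$. On the other hand, Young's inequality and (F1) give
\[
 E(u^n,w^{n'})\ls(k\delta^2L^2)^{\frac12}\|u^n\|_{L^4}\|w^{n'}\|_{L^4}\ls(\delta^2L)^{\frac12}2^{-(n+n')/2}.
\]
The minimum of the two bounds sums to $O(\log^2(2+\delta^2L))$.
\end{proof}

The second estimate says that a Schr\"odinger wave cannot stay near a light cone, even if it travels at the speed of sound.

\begin{lemma}\label{lem:cone}
Let $N,R\ge1$, and let $u\in Y$ have spatial Fourier support in $\{|\xi|\ls N\}$. Then
\[
 \int_{R/2\le|t|\le2R}\int\lr{|x|-|t|}^{-2}|u|^2\,dx\,dt\ls NR^{\frac{15}{16}}\|u\|_Y^2 .
\]
\end{lemma}
\begin{proof}
Let $G=\lr{|x|-|t|}^{-1}\ind_{R/2\le|t|\le2R}$, and first let $u=e^{it\Delta}f$ with $\|f\|_{L^2}=1$. Take a smooth partition $\sum\phi_j^2=1$ adapted to cubes of side $R^{1/2}$, and let $e_j$ be the direction of the centre of the $j$th cube. On the support of $\phi_j$ we have $G\ls G_j:=\lr{e_j\cdot x-|t|}^{-1}$. Indeed, either $|x|=e_j\cdot x+O(1)$, or $|x|\le R/4$ and $G\ls R^{-1}$.

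On $J=[t_0,t_0+R^{1/4}]$ let $u_j=e^{i(t-t_0)\Delta}(\phi_ju(t_0))$. Duhamel's formula for the commutator $[\Delta,\phi_j]$ gives $\sum_j\|\phi_ju(t)-u_j(t)\|_{L^2}^2\ls N^2R^{-1/2}$. The one-dimensional Strichartz estimate, in the form $L^4_tL^\infty_{e_j\cdot x}L^2_{e_j^\perp}$, gives $\|G_ju_j\|_{L^2(J\times\R^3)}^2\ls|J|^{1/2}\|\phi_ju(t_0)\|_{L^2}^2$. Summing over $j$ and over $O(R^{3/4})$ intervals, we find $\|Gu\|_{L^2_{t,x}}^2\ls N^2R^{7/8}$.

Interpolation with mass conservation yields $\|Gu\|_{L^4_tL^2_x}\ls N^{1/2}R^{7/32}$. This extends to $Y$, and H\"older's inequality in time finishes the proof.
\end{proof}

\section{Bilinear estimates near the cone}\label{sec:bil}

In Sections \ref{sec:bil}--\ref{sec:quad} we fix $k\in2^\Z$ and $\lambda_1,\dots,\lambda_4\in2^\N$, and set
\[
 N=\max\{e^{10},k,k^{-1},\lambda_1,\dots,\lambda_4\},\qquad\Lambda(\lambda,\lambda')=\frac{\min\{\lambda,\lambda'\}^{1/2}}{\max\{\lambda,\lambda'\}},\qquad\Lambda_{ij}=\Lambda(\lambda_i,\lambda_j)\ge N^{-1}.
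\]

\subsection{The resonant set}
Let $\xi$ and $\eta$ be the frequencies of the two factors in $u_1\ov u_2$. Put
\[
 \zeta=\xi-\eta,\qquad\omega=\frac\zeta{|\zeta|},\qquad Z=\xi+\eta-\omega,\qquad\Omega=|\xi|^2-|\eta|^2-|\zeta|=\zeta\cdot Z .
\]
The three group velocities are $\omega$ and
\begin{equation}\label{eq:vel}
 2\xi=\omega+\zeta+Z,\qquad2\eta=\omega-\zeta+Z .
\end{equation}
The closure of $\{Z=0\}$ is the graph
\[
 \cP=\{(\xi,T(\xi)):|\xi|\ge\tfrac12\},\qquad T(\xi)=\frac\xi{|\xi|}-\xi .
\]
Since $(\xi-\frac Z2,\eta-\frac Z2)\in\cP$, we have $\dist((\xi,\eta),\cP)\le|Z|$. Where $|\zeta|\approx k$, the derivative of $Z$ is $O(1+k^{-1})$.

\begin{lemma}\label{lem:LW}
Let $r\le r'\ll\min\{k,\rho\}$ and $r\ll k\rho$. Let $B,B'$ be boxes with sides $O(r'),O(r),O(r)$, whose first axes point in the direction $e$ of the difference of their centres. Suppose that $B\times B'$ contains a point with $|\zeta|\approx k$ and $|Z|\approx\rho$. If $f,h\ge0$ are supported in $B,B'$ and $|\alpha|\ll k\rho$, then
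\[
 \int\Big(\int\dirac\big(\Omega(\xi,\xi-\zeta)-\alpha\big)f(\xi)h(\xi-\zeta)\,d\xi\Big)^2d\zeta\ls\frac r{k\rho}\|f\|_{L^2}^2\|h\|_{L^2}^2 .
\]
\end{lemma}
\begin{proof}
Write $\zeta=\kappa\omega$, where $\omega$ lies in a cap $\Theta$ of radius $O(r/k)$ about $e$. Let $p_\pm=\frac12(1+\alpha/\kappa\pm\kappa)$. The inner integral is $(2\kappa)^{-1}$ times an integral over the plane $\xi\cdot\omega=p_+$. By Cauchy--Schwarz its square is at most
\[
 (2\kappa)^{-2}\int\dirac(\xi\cdot\omega-p_+)f(\xi)^2\,d\xi\int\dirac(\eta\cdot\omega-p_-)h(\eta)^2\,d\eta .
\]
We have $d\zeta=\kappa^2d\kappa\,d\omega$. Integrating in $\kappa$ bounds the left side of the claim by
\[
 \frac12\iint f(\xi)^2h(\eta)^2\int_\Theta\dirac(G(\omega))\,d\omega\,d\xi\,d\eta,\qquad G(\omega)=\omega\cdot(\xi+\eta)-1-\frac\alpha{\omega\cdot(\xi-\eta)} .
\]
Let $Z_0$ be the value of $Z$ at the centre of $B\times B'$. The variation of $Z$ on $B\times B'$ is $O(r'+r/k)\ll\rho$. We may assume that $\Omega=\alpha$ at some point of $B\times B'$. Then $|Z_0\cdot e|\ll\rho$, and so $|Z_0^\perp|\approx\rho$. On $\Theta$ the spherical gradient of $G$ equals
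\[
 Z_0^\perp+O\big(r+(1+\rho)r/k+|\alpha|r/k^2\big),
\]
and the error is $\ll\rho$. Hence $\int_\Theta\dirac(G)\,d\omega\ls r/(k\rho)$.
\end{proof}

\subsection{Functions of bounded modulation}
Let $W$ be a wave with $|\zeta|\approx k$ and modulation $\ls\mu_0$. Let $U_1,U_2$ be Schr\"odinger waves with modulations $\ls\mu_1,\mu_2$, and put $\mu^*=\max\mu_j$. For $E\subset\R^6$, let $\Gamma(E)$ be the best constant in
\[
 \int_{(\xi,\eta)\in E}\big|\widetilde W(\tau_1-\tau_2,\xi-\eta)\widetilde U_1(\tau_1,\xi)\widetilde U_2(\tau_2,\eta)\big|\le\Gamma(E)(\mu_0\mu_1\mu_2)^{\frac12}\|W\|_{L^2}\|U_1\|_{L^2}\|U_2\|_{L^2}.
\]
On the support of the integrand $|\Omega|\ls\mu^*$.

\begin{lemma}\label{lem:dyadic}
\textup{(i)} If on $E$ one of $\xi,\eta$ stays in a ball of radius $r$, then $\Gamma(E)^2\ls r/\mu^*$. If moreover $|Z|\ls\rho$ on $E$ and $r\ls\rho$, then $\Gamma(E)^2\ls N^Cr\rho/\mu^*$.

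\textup{(ii)} If $|Z|\approx\rho$ on $E$, then $\Gamma(E)^2\ls\min\{(1+k+\rho)^{-1},\,N^C\rho^2/\mu^*\}$.
\end{lemma}
\begin{proof}
We may take all Fourier transforms to be non-negative.

(i) By orthogonality we may localise all three spatial frequencies to cubes of side $r$. Place the function with modulation $\mu^*$ in $L^2_{t,x}$, and apply \eqref{eq:sup} to the other two. At least one of these is a Schr\"odinger wave. We put it in $L^2_tL^6_x$ and the other in $L^\infty_tL^3_x$, so their product is $O(r^{1/2})$ in $L^2_{t,x}$. This gives the first bound, which implies the second unless $\rho\ll N^{-2}$. In that case \eqref{eq:vel} shows that the three velocities are $\gtrsim k$ apart in one direction throughout the cubes. Then (F2) gives $\Gamma^2\ls r^2/(k\mu^*)$.

(ii) For a small $c>0$ let $r'=c\min\{k,\rho\}$ and $r=c\min\{k,\rho,k\rho\}$. Then
\[
 \frac r{k\rho}\approx\frac1{1+k+\rho},\qquad\frac rk\approx\min\Big\{1,\frac\rho{1+k}\Big\}.
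\]
Cover $\{|\zeta|\approx k\}$ by boundedly overlapping boxes $b$ with sides $r',r,r$, centre $\zeta_b$ and first axis $e_b=\zeta_b/|\zeta_b|$. For each $b$, tile $\R^3$ by translates $B$ of $b$. If $\zeta\in b$ and $\xi\in B$, then $\eta\in B-b$.

By \eqref{eq:vel}, only tiles in a ball of radius $O(\rho)$ about $\frac12(\zeta_b+e_b)$ contribute. These balls overlap boundedly, because a point in one of them determines $|\zeta_b|$ up to $O(r')$ and $e_b$ up to $O(r/k)$. By Cauchy--Schwarz in $B$ and then in $b$, it suffices to treat a single triple $(b,B,B-b)$.

The bound $N^C\rho^2/\mu^*$ now follows from (i). It remains to show that $\Gamma^2\ls r/(k\rho)$. If $\mu^*\ll k\rho$, this follows from \eqref{eq:sup} and Lemma \ref{lem:LW}. If $\mu^*\gtrsim k\rho$, it is enough to prove $\Gamma^2\ls r/\mu^*$, which is (i) when $r'\approx r$.

In the remaining case $k,\rho\ll1$, so $|\xi|\approx|\eta|\approx1$. We argue as in (i). For two free Schr\"odinger waves, (F2) bounds the squared $L^2$ norm of the product by $r^2/k\le r$. For a wave and a Schr\"odinger wave with output frequency $|\xi'|\approx1$, Cauchy--Schwarz bounds it by
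\[
 \sup_{\tau,\xi'}\int_b\dirac\big(\tau+|\xi'\pm\zeta|^2\pm|\zeta|\big)\,d\zeta\ls\int_{|\kappa-|\zeta_b||\ls r'}\kappa\,d\kappa\ls kr'\le r ,
\]
where we used polar coordinates about $\xi'$.
\end{proof}

\subsection{Transference to $Y$}
Fix a dyadic $\delta_0\approx k$ with $\delta_0\ll k$. A pair of cubes $(B_1,B_2)$ of side $\delta\le\delta_0$ is \emph{admissible} if $B_1\times B_2$ contains a point with $k/2\le|\zeta|\le2k$, and if
\[
 |\xi|+|\eta|\ls N\quad\text{and}\quad|Z|\ls N^2\delta\qquad\text{on }B_1\times B_2 .
\]
For $R>0$ we write
\[
 y=R\delta^2,\qquad\cL=\log(N+y+y^{-1}),\qquad\|F\|_R^2=\int R\lr{R(\tau+|\zeta|)}^{-10}|\widetilde F(\tau,\zeta)|^2\,d\tau\,d\zeta .
\]

\begin{proposition}\label{prop:size}
Let $(B_1,B_2)$ be admissible. Let $u_j$ have frequency $\lambda_j$ and spatial Fourier support in $B_j$, with $\|u_j\|_Y\le1$. Then:
\begin{itemize}
\item[(a)] $\|u_1\ov u_2\|_R\ls\cL^C\Lambda_{12}$.
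\item[(b)] If $\widehat u_2$ is supported in a ball of radius $\ve\delta$ with $\ve\le1$, then $\|u_1\ov u_2\|_R\ls\cL^CN^C\ve^{1/3}y^{1/2}$.
\item[(c)] If $1\le h\le y$ and one of the $u_j$ is replaced by $C_{>h\delta^2}u_j$, then $\|u_1\ov u_2\|_R\ls\cL^CN^Ch^{-1/2}$.
\end{itemize}
\end{proposition}
\begin{proof}
Put $\ve=1$ in (a) and (c). By duality and a dyadic decomposition of the weight, it suffices to bound $|\int\ov Wu_1\ov u_2|$ by $\mu_0^{1/2}$ times the stated quantities. Here $\mu_0\ge1/R$, and $W$ is an $L^2$-normalised wave of modulation $\le\mu_0$ with spatial Fourier support in $B_1-B_2$.

Define $\psi_q$ with $\xi_0$ the centre of $B_1$, with $e$ the direction of the difference of the centres, and with $L\approx N^{C_1}(R+\delta^{-2})\ve^{-1}$ for a large $C_1$. Multiplication by $\psi_q$ moves spatial frequencies by $O(N^{-C_1}\ve\delta)$. It changes the modulations of $u_1,u_2$ by $O(1/L)$, by \eqref{eq:box}. By \eqref{eq:vel} we have $|\omega-2\xi_0|\ls N$ and $|(\omega-2\xi_0)^\perp|\ls N^2\delta$. Hence
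\begin{equation}\label{eq:shift}
 \big|\tau'+|\zeta+\zeta'|-|\zeta|\big|\ls N^C/L\qquad\text{for }\zeta\in B_1-B_2\text{ and }(\tau',\zeta')\text{ in }\eqref{eq:box},
\end{equation}
so $\psi_qW$ has modulation $\ls\mu_0$.

Insert the constant $\int\psi_q^3\,dq$, and decompose $u_j=\sum u_j^{[\mu_j]}$. Cauchy--Schwarz in $q$ and Lemma \ref{lem:flux} give
\begin{equation}\label{eq:trans}
 \Big|\int\ov Wu_1\ov u_2\Big|\ls\mu_0^{\frac12}\log^2(2+\delta^2L)\sum_{\mu_1,\mu_2\ge1/L}\Gamma(E),
\end{equation}
where $E$ is a slight enlargement of the product of the spatial Fourier supports. Lemma \ref{lem:dyadic}(i) gives
\begin{equation}\label{eq:G1}
 \Gamma(E)\ls N^C\big(\ve\delta^2/\max\{R^{-1},\mu_1,\mu_2\}\big)^{\frac12}.
\end{equation}
There are $O(\log^2(2+\mu L))$ pairs with $\mu_1,\mu_2\le\mu$, so (b) follows. In (c) only terms with $\max\{\mu_1,\mu_2\}\gtrsim h\delta^2$ occur, and (c) follows too.

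For (a) we claim that $\Gamma(E)\ls\cL\Lambda_{12}$. If $\lambda_1$ and $\lambda_2$ are not comparable, then $\mu^*\gtrsim|\Omega|\approx\max\{\lambda_1,\lambda_2\}^2$, and Lemma \ref{lem:dyadic}(i) applies with $r\approx\min\{\lambda_1,\lambda_2\}$. If they are comparable, split $E$ into the shells $|Z|\approx\rho\ls N^2\delta$. On each shell $\lambda_1\ls1+k+\rho$, so Lemma \ref{lem:dyadic}(ii) gives $\Gamma\ls\min\{\Lambda_{12},N^C\rho R^{1/2}\}$. The sum over dyadic $\rho$ is $O(\cL\Lambda_{12})$, as claimed. In \eqref{eq:trans} we use the claim when $\mu_1,\mu_2\le N^{C_2}\delta^2$, for a large $C_2$, and \eqref{eq:G1} otherwise.
\end{proof}

\section{Decay in the time separation}\label{sec:decay}

Fix a smooth symbol $a$ supported in $\{\frac12\le|\zeta|\le2\}$, and define
\[
 Q(F,F')=\iint_{t'<t}\big\langle e^{-i(t-t')|\nabla|}a(D/k)F'(t'),F(t)\big\rangle_{L^2}\,dt'\,dt .
\]
Let $\chi=\ind_{(0,\infty)}\varphi$. For $R\in2^\Z$, let $Q_R$ be obtained by inserting $\chi((t-t')/R)$. Then
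\[
 Q_R(F,F')=\langle K_R*F',F\rangle,\qquad\widetilde K_R(\tau,\zeta)=R\,\widehat\chi\big(R(\tau+|\zeta|)\big)a(\zeta/k),
\]
and in particular
\begin{equation}\label{eq:CS}
 |Q_R(F,F')|\ls\|F\|_R\|F'\|_R .
\end{equation}

Cubes $B_1,\dots,B_4$ of side $\delta$ form a \emph{separated quadruple} if the following hold: $(B_1,B_2)$ and $(B_3,B_4)$ are admissible; $B_1-B_2$ meets $B_3-B_4$; and $|Z|\ge\delta$ on $B_1\times B_2$ or on $B_3\times B_4$. In this situation \eqref{eq:vel} gives
\begin{equation}\label{eq:near}
 \dist(B_1,B_3)+\dist(B_2,B_4)\ls N^2\delta .
\end{equation}

\begin{proposition}\label{prop:decay}
There is an absolute constant $\gamma\in(0,1)$ with the following property. Let $B_1,\dots,B_4$ be a separated quadruple, and let $u_j\in Y$ have frequency $\lambda_j$ and spatial Fourier support in $B_j$. Then
\[
 |Q_R(u_1\ov u_2,u_3\ov u_4)|\ls N^Cy^{-\gamma}\prod_{j=1}^4\|u_j\|_Y .
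\]
\end{proposition}

For $y\le N^K$ with $K$ any fixed constant, this follows from \eqref{eq:CS} and Proposition \ref{prop:size}(a). In the rest of the section we therefore assume $y\ge N^K$, with $K$ large compared to all the exponents $C$ that occur. Put $\sigma=10^{-3}$ and
\[
 \mu=\delta^2y^\sigma\ \text{ if }\delta\le y^{-2\sigma},\qquad\mu=y^{-3\sigma}\ \text{ if }\delta>y^{-2\sigma}.
\]
Since $R\ge y/N^2$, in both cases
\begin{equation}\label{eq:mu}
 \mu\le\delta y^{-\sigma},\qquad R\mu\ge y^{\frac12}.
\end{equation}

\subsection{An oscillatory integral}
We need H\"ormander's $L^2$ theorem in its form for Radon transforms, with polynomial control of the constants. The argument is the classical one; compare \cite[Chapters IX and XI]{St}.

\begin{lemma}\label{lem:FIO}
Let $M\ge2$. Let $b$ be smooth and supported in the ball of radius $M$ in $\R^2_p\times\R^2_q$. Let $\Psi$ be real and smooth on the $M^{-1}$-neighbourhood of the support of $b$. Suppose that the derivatives of $b$ and $\Psi$ up to order $10$ are bounded by $M$, and that
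\[
 \mathcal D(\Psi):=\det\begin{pmatrix}\Psi&\nabla_q\Psi^T\\\nabla_p\Psi&\nabla_p\nabla_q\Psi\end{pmatrix}
\]
satisfies $|\mathcal D(\Psi)|\ge M^{-1}$ on the support of $b$. Then for $R\ge1$ the operator with kernel $R\widehat\chi(R\Psi)b$ has norm $\ls M^CR^{-1/2}$ on $L^2(\R^2)$.
\end{lemma}
\begin{proof}
Take $\phi\in C_0^\infty((1,2))$ with integral one. The kernel equals
\[
 R\iint e^{-iRp_0q_0\Psi(p,q)}\chi(p_0q_0)\,q_0\phi(q_0)\,b(p,q)\,dp_0\,dq_0 .
\]
It is therefore enough to show that the operator on $L^2(\R^3)$ with this phase and amplitude, in the variables $X=(p_0,p)$ and $X'=(q_0,q)$, has norm $\ls M^CR^{-3/2}$.

The mixed Hessian of $H=p_0q_0\Psi$ has determinant $(p_0q_0)^2\mathcal D(\Psi)$. Split the amplitude into $M^C$ pieces supported in balls of radius $M^{-C}$, so small that on each of them $|\nabla_{X'}H(X,X')-\nabla_{X'}H(X_1,X')|\ge M^{-C}|X-X_1|$. For each piece, four integrations by parts bound the kernel of the operator times its adjoint by $M^C\lr{R(X-X_1)}^{-4}$. Schur's test concludes the proof.
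\end{proof}

\subsection{Free solutions}

\begin{lemma}\label{lem:free}
Let $U_j=e^{it\alpha_j}e^{it\Delta}f_j$, where $|\alpha_j|\ls\mu$, $\|f_j\|_{L^2}=1$, and $\widehat f_j$ is supported within $\delta/y$ of $B_j$. Then $|Q_R(U_1\ov U_2,U_3\ov U_4)|\ls N^Cy^{-\sigma/2}$.
\end{lemma}
\begin{proof}
Write the four frequencies as $\xi$, $\eta$, $\xi-\nu$, $\eta-\nu$. Put $\alpha'=\alpha_1-\alpha_2$ and $\alpha=\alpha'-\alpha_3+\alpha_4$. The form equals
\[
 \int\dirac(2\nu\cdot\zeta-\alpha)\,R\widehat\chi\big(R(\alpha'-\Omega)\big)a(\zeta/k)\,G_\nu(\xi)H_\nu(\eta)\,d\xi\,d\eta\,d\nu,
\]
where $G_\nu=\ov{\widehat f_1}\,\widehat f_3(\cdot-\nu)$ and $H_\nu=\widehat f_2\,\ov{\widehat f_4}(\cdot-\nu)$. We split the integral at $|\nu|=\nu_0:=\delta y^{-\sigma/2}$.

\textbf{Case 1: $|\nu|\ge\nu_0$.} Fix $\nu$, and take the first coordinate axis in its direction. The Dirac measure gives a factor $(2|\nu|)^{-1}$ and forces $\xi=(z,p)$, $\eta=(z-z_0,q)$ with $p,q\in\R^2$ and $z_0=\alpha/(2|\nu|)$. By \eqref{eq:mu}, $|z_0|\ls y^{-\sigma/2}$ and $|\alpha'|\ls Ny^{-\sigma}$. For fixed $|z|\ls N$ and $|p-q|\approx k$, the function $\Psi=\alpha'-\Omega$ therefore differs from $-\Omega_0$ by $O(N^Cy^{-\sigma/2})$ in $C^{10}$, where
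\[
 \Omega_0(p,q)=|p|^2-|q|^2-|p-q| .
\]
Write $p-q=\kappa\omega$. Then
\[
 \nabla_p\nabla_q\Omega_0=\frac{I-\omega\omega^T}\kappa,\qquad\omega\cdot\nabla_p\Omega_0=\kappa+\frac{\Omega_0}\kappa,\qquad\omega\cdot\nabla_q\Omega_0=\kappa-\frac{\Omega_0}\kappa ,
\]
and consequently
\[
 \mathcal D(\Omega_0)=-\kappa+\kappa^{-3}\Omega_0^2 .
\]
Thus $|\mathcal D(\Psi)|\gtrsim k$ wherever $|\Psi|\ll k^2$. Cut off smoothly to this region and to $|p|\ls N$, and apply Lemma \ref{lem:FIO} with $M=N^C$. Where $|\Psi|\gtrsim k^2$ the kernel is $O(N^CR^{-1})$. So the operator in $(p,q)$ has norm $\ls N^CR^{-1/2}$.

Since $\int\|G_\nu\|_{L^2}^2d\nu=\int\|H_\nu\|_{L^2}^2d\nu=1$, Cauchy--Schwarz in $z$ and $\nu$ bounds this case by $N^CR^{-1/2}\nu_0^{-1}=N^Cy^{(\sigma-1)/2}$.

\textbf{Case 2: $|\nu|\le\nu_0$.} The values of $Z$ for the two pairs differ by $2\nu$. By separation, both have size $\approx\rho$ for some $\rho\gtrsim\delta$. Take absolute values, so that we may assume $\widehat f_j\ge0$, and split each $\widehat f_j$ into pieces $\widehat f_{j,B}$ supported in cubes $B$ of side $\nu_0$. The cubes for $j=1,3$ must be adjacent, and so must those for $j=2,4$.

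For a contributing pair of cubes, let $F$ be the corresponding piece of $U_1\ov U_2$. We have $\nu_0\ll\min\{k,\rho,k\rho\}$ and $\mu\ll k\rho$. So Lemma \ref{lem:LW} applies on each shifted cone $\tau+|\zeta|=\alpha_0$ with $|\alpha_0|\le\mu$. For $|\alpha_0|>\mu$ we use (F2) and \eqref{eq:mu}. This gives
\[
 \|F\|_R^2\ls\Big(\frac{\nu_0}{k\delta}+R(R\mu)^{-10}\frac{\nu_0^2}k\Big)\|f_{1,B}\|_{L^2}^2\|f_{2,B'}\|_{L^2}^2\ls Ny^{-\sigma/2}\|f_{1,B}\|_{L^2}^2\|f_{2,B'}\|_{L^2}^2 .
\]
The same holds for $U_3\ov U_4$. We conclude by the pointwise bound on $\widetilde K_R$ behind \eqref{eq:CS}, and Cauchy--Schwarz in $B$ and $B'$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:decay}}
Normalise $\|u_j\|_Y=1$ and split $u_j=C_{\le\mu}u_j+C_{>\mu}u_j$.

\textbf{Case 1: some factor has high modulation.} If $\delta\le y^{-2\sigma}$, then \eqref{eq:CS} and Proposition \ref{prop:size}(a),(c) give the bound $\cL^CN^Cy^{-\sigma/2}$.

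Let $\delta>y^{-2\sigma}$, and suppose that the factor is $C_{>\mu}u_1$. The other choices are symmetric, with the adjoint kernel if $j=3,4$. Put $W=K_R*(u_3\ov u_4)$. Foliating by shifted cones, the wave Strichartz estimate and Proposition \ref{prop:size}(a) give
\[
 \|W\|_{L^4_{t,x}}\ls k^{\frac12}\|u_3\ov u_4\|_R\ls N\cL^C .
\]
By (F3) and translates of Lemma \ref{lem:cone}, $\|W\|_{L^\infty_{t,x}}\ls N^CR^{-1/16}$. Hence $\|W\|_{L^5_{t,x}}\ls N^C\cL^CR^{-1/80}$, and this term is at most
\[
 \|C_{>\mu}u_1\|_{L^2_{t,x}}\|u_2\|_{L^{10/3}_{t,x}}\|W\|_{L^5_{t,x}}\ls N^C\cL^Cy^{\frac{3\sigma}2-\frac1{80}}\ls N^Cy^{-\sigma}.
\]

\textbf{Case 2: all factors have modulation $\ls\mu$.} Let $F=u_1\ov u_2$ and $F'=u_3\ov u_4$. Define $\psi_q$ from $(B_1,B_2)$ as in the proof of Proposition \ref{prop:size}, but with $L\approx yR$. By Plancherel,
\[
 \int Q_R(\psi_q^2F,\psi_q^2F')\,dq=\|\psi\|_{L^4}^4\int K^\sharp\,\widetilde{F'}\,\ov{\widetilde F}\,d\tau\,d\zeta ,
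\]
where $K^\sharp$ is an average of translates of $\widetilde K_R$ by vectors in twice the box \eqref{eq:box}. By \eqref{eq:shift}, on the support of $\widetilde F$ we have
\[
 |K^\sharp-\widetilde K_R|\ls N^Cy^{-1}R\lr{R(\tau+|\zeta|)}^{-10}.
\]
By Proposition \ref{prop:size}(a), replacing $\widetilde K_R$ by $K^\sharp$ therefore costs only $N^C\cL^Cy^{-1}$.

Now split each $u_j$ into the $O(\log y)$ pieces $u_j^{[\mu_j]}$ with $1/L\le\mu_j\ls\mu$. By \eqref{eq:box} and \eqref{eq:near}, the function $\psi_qu_j^{[\mu_j]}$ has modulation $\ls\min\{N^C\mu_j,\mu\}$. Its spatial frequencies lie within $\delta/y$ of $B_j$. So \eqref{eq:sup} and Lemma \ref{lem:free} give
\[
 \int|Q_R(\psi_q^2F,\psi_q^2F')|\,dq\ls N^Cy^{-\frac\sigma2}\sum_{\mu_1,\dots,\mu_4}\int\prod_{j=1}^4\mu_j^{\frac12}\|\psi_qu_j^{[\mu_j]}\|_{L^2_{t,x}}\,dq .
\]
Both pairs satisfy the hypothesis of Lemma \ref{lem:flux}. By Cauchy--Schwarz the right side is $\ls N^C\cL^Cy^{-\sigma/2}$. This proves the proposition with $\gamma=\sigma/4$. \qed

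\section{The quadrilinear estimate}\label{sec:quad}

\begin{theorem}\label{thm:quad}
There is an absolute constant $C_0$ such that, if $u_j\in Y$ has frequency $\lambda_j$ and compact support in time for $j=1,\dots,4$, then
\[
 |Q(u_1\ov u_2,u_3\ov u_4)|\ls(\log N)^{C_0}\Lambda_{12}\Lambda_{34}\prod_{j=1}^4\|u_j\|_Y .
\]
\end{theorem}
\begin{proof}
Write $A_j=A_{u_j}$, $\theta=1/\log N$ and $\beta=\gamma\theta/6$.

\textbf{Step 1: summation in $R$.} Suppose that the $\widehat u_j$ are supported in a separated quadruple at scale $\delta$. Suppose also that $\widehat u_2$ and $\widehat u_4$ are supported in balls of radii $\ve_2\delta$ and $\ve_4\delta$, with $\ve_2,\ve_4\le1$. By \eqref{eq:CS} and Propositions \ref{prop:size} and \ref{prop:decay}, the ratio $|Q_R|/(\Lambda_{12}\Lambda_{34}\prod\|u_j\|_Y)$ is bounded by a constant times each of
\[
 \cL^C,\qquad\cL^CN^C(\ve_2\ve_4)^{\frac13}y,\qquad N^Cy^{-\gamma}.
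\]
Take the geometric mean with weights $(1-\theta,\theta,0)$ if $y\le1$, and with weights $(1-\theta-\frac{\gamma\theta}2,\frac{\gamma\theta}2,\theta)$ if $y>1$. Since $N^{C\theta}\ls1$, the result is $\ls\cL^C(\ve_2\ve_4)^\beta\min\{y,y^{-1}\}^\beta$. Summing over $R\in2^\Z$ gives
\begin{equation}\label{eq:unit}
 |Q|\ls(\log N)^C\Lambda_{12}\Lambda_{34}(\ve_2\ve_4)^\beta\prod_j\|u_j\|_Y .
\end{equation}

\textbf{Step 2: a two-particle weight.} Keep the separated quadruple, but drop the hypothesis on the balls. Given $\eta_0\in\R^3$, split $\widehat u_4$ into the parts where $|\eta-\eta_0|>\delta/2$, and where $\ve\delta/2<|\eta-\eta_0|\le\ve\delta$ for dyadic $\ve\le\frac12$. Apply \eqref{eq:unit} to each part and use Cauchy--Schwarz. At the cost of a factor $\beta^{-1/2}\approx(\log N)^{1/2}$, this replaces $\ve_4^\beta\|u_4\|_Y$ by
\[
 \Big(\int\min\{1,|\eta-\eta_0|/\delta\}^\beta A_4(\eta)^2\,d\eta\Big)^{\frac12}.
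\]
Do the same for $u_2$, with a centre $\eta_0'$. The centres are arbitrary. We square the resulting inequality, take $\eta_0=T(\xi)$ and $\eta_0'=T(\xi')$, and average with respect to $A_1(\xi)^2d\xi$ and $A_3(\xi')^2d\xi'$. With $\vartheta_\delta(\xi,\eta)=\min\{1,|\eta-T(\xi)|/\delta\}^\beta$, this gives
\begin{equation}\label{eq:two}
 |Q|\ls(\log N)^C\Lambda_{12}\Lambda_{34}\Big(\iint_{B_1\times B_4}\vartheta_\delta A_1(\xi)^2A_4(\eta)^2\Big)^{\frac12}\Big(\iint_{B_3\times B_2}\vartheta_\delta A_3(\xi)^2A_2(\eta)^2\Big)^{\frac12}.
\end{equation}

\textbf{Step 3: Whitney decomposition.} Now let the $u_j$ be general. Call a pair of dyadic cubes of side $\delta$ \emph{close} if $\dist(B\times B',\cP)\le\delta$. The parents of a close pair are close. For dyadic $\delta\le\delta_0$, let $\mathcal Q_\delta$ consist of the quadruples of dyadic cubes of side $\delta$ such that
\begin{itemize}
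\item $(B_1,B_2)$ and $(B_3,B_4)$ are not both close, and
\item if $\delta<\delta_0$, then both pairs of parents are close.
\end{itemize}
The products $B_1\times\dots\times B_4$ partition the complement of $\cP\times\cP$. On the Fourier side, $Q$ is an integral over a bounded set of times and over the hyperplane $\xi_1-\xi_2=\xi_3-\xi_4$. Its integrand is dominated by the integrable function $C\prod A_j(\xi_j)$, and $\cP\times\cP$ is a null set in the hyperplane. So $Q$ is the sum of the contributions of these quadruples.

Discard the quadruples whose contribution vanishes because of the supports. Those that remain are separated. Indeed, $|Z|>\delta$ on a pair that is not close. Also $|Z|\ls N\delta$ on both pairs if $\delta<\delta_0$, while $|Z|\ls N\ls N^2\delta_0$ in any case.

Let $\delta<\delta_0$. Then $|\xi|\ge\frac14$ on $B_1$ and $B_3$, and $T$ is Lipschitz in that region. So $B_2$ lies within $O(\delta)$ of $T(B_1)$, and $B_4$ lies within $O(\delta)$ of $T(B_3)$. By \eqref{eq:near},
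\begin{equation}\label{eq:supp}
 |\eta-T(\xi)|\ls N^2\delta\qquad\text{on }B_1\times B_4\text{ and on }B_3\times B_2 .
\end{equation}
Moreover, $B_1$ determines $B_2$ up to $O(1)$ choices. This is also true for $\delta=\delta_0$, because $|\zeta|\approx\delta_0$. Since $B_1-B_2$ meets $B_3-B_4$, each pair $(B_1,B_4)$ belongs to $O(1)$ quadruples. Likewise each pair $(B_3,B_2)$ belongs to $O(1)$ quadruples.

Sum \eqref{eq:two} by Cauchy--Schwarz over all quadruples and all $\delta$. For $\delta=\delta_0$ we use $\vartheta_\delta\le1$. For the other scales we use \eqref{eq:supp} and the pointwise bound
\[
 \sum_{\delta\in2^\Z}\vartheta_\delta(\xi,\eta)\ind_{|\eta-T(\xi)|\ls N^2\delta}\ls\log N+\beta^{-1}\ls\log N .
\]
The theorem follows.
\end{proof}

\section{Well-posedness results}\label{sec:wp}

Fix $m=C_0+2$. We work forward in time, and let $Y^s_+$ be the subspace of $Y^s$ of functions vanishing for $t<0$. Define
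\begin{gather*}
 \cW(u',u'')(t)=i\int_0^te^{i(t-t')|\nabla|}|\nabla|(\ov{u'}u'')(t')\,dt',\\
 L_gu=\cI\big[\Re(e^{it|\nabla|}g)u\big],\qquad\cN(u,u',u'')=\cI\big[\Re(\cW(u',u''))u\big].
\end{gather*}
These are understood as sums of their Littlewood--Paley pieces. For $t\ge0$, the system \eqref{eq:Z1} reads
\begin{equation}\label{eq:fp}
 u=e^{it\Delta}f+L_gu+\cN(u,u,u),\qquad V=e^{it|\nabla|}g+\cW(u,u).
\end{equation}

\subsection{Nonlinear estimates}

\begin{proposition}\label{prop:nl}
Let $s'>0$ and $-\frac12<\ell<\min\{s',2s'-\frac12\}$. Let $g\in H^\ell_m$ and $u,u',u''\in Y^{s'}_+$.
\begin{itemize}
\item[(i)] $\sum_k\|\dot P_k\cW(u',u'')\|_{L^\infty_tH^\ell_m}\ls\|u'\|_{Y^{s'}}\|u''\|_{Y^{s'}}$. Moreover $e^{-it|\nabla|}\cW(u',u'')$ is continuous in $H^\ell_m$ and converges there as $t\to\infty$.
\item[(ii)] If $0\le s''<s'+\frac12+\min\{\ell,0\}$ and $s''<\ell+1$, then
\[
 \|L_gu\|_{Y^{s''}}\ls\|g\|_{H^\ell_m}\|u\|_{Y^{s'}},\qquad\|\cN(u,u',u'')\|_{Y^{s''}}\ls\|u\|_{Y^{s'}}\|u'\|_{Y^{s'}}\|u''\|_{Y^{s'}},
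\]
and both functions are continuous in $H^{s''}$. The condition $s''<\ell+1$ is needed only for the pieces in which the output frequency is at least $2^{10}$ times the frequency of $u$.
\item[(iii)] If $u$ is replaced by $\ind_Ju$ in \textup{(ii)}, then both operator norms tend to zero as $|J|\to0$, uniformly in the position of $J$. For fixed $g$, the first also tends to zero as $\inf J\to\infty$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $M(k,\lambda,\lambda')=\log^{C_0}(e+k^{-1}+\lambda+\lambda')\Lambda(\lambda,\lambda')$ if $k\ls\lambda\approx\lambda'$ or $k\approx\max\{\lambda,\lambda'\}$. Put $M=0$ otherwise, in which case the interactions below vanish.

For a bounded interval $J$ we have $\|\int_Je^{it|\nabla|}\dot P_kF\,dt\|_{L^2}^2=2\Re Q(\ind_JF,\ind_JF)$, with $a=\varphi(|\cdot|)^2$. So Theorem \ref{thm:quad} and complex conjugation give
\begin{equation}\label{eq:d1}
 \Big\|\int_Je^{\pm it|\nabla|}\dot P_k(u_\lambda\ov{w}_{\lambda'})\,dt\Big\|_{L^2}\ls M(k,\lambda,\lambda')\|u_\lambda\|_Y\|w_{\lambda'}\|_Y .
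\end{equation}
By Lemma \ref{lem:energy} it follows that
\begin{equation}\label{eq:d2}
 \|P_{\lambda'}L_{\dot P_kg}u_\lambda\|_Y\ls M(k,\lambda,\lambda')\varpi(k)^{-1}\|g\|_{H^\ell_m}\|u_\lambda\|_Y .
\end{equation}
Testing the cubic term as in Lemma \ref{lem:energy} produces $k$ times a form $Q$ and the conjugate of such a form, with $a(\zeta)=|\zeta|\varphi(|\zeta|)$. All four functions may be cut off to a bounded time interval. Hence
\begin{equation}\label{eq:d3}
 \big\|P_{\lambda'}\cI\big[\Re(\dot P_k\cW(u'_{\lambda_3},u''_{\lambda_4}))u_\lambda\big]\big\|_Y\ls kM(k,\lambda,\lambda')M(k,\lambda_3,\lambda_4)\|u_\lambda\|_Y\|u'_{\lambda_3}\|_Y\|u''_{\lambda_4}\|_Y .
\end{equation}
The norm bounds in (i) and (ii) thus follow from
\[
 \sum_{k,\lambda,\lambda'}\varpi(k)kM(k,\lambda,\lambda')(\lambda\lambda')^{-s'}<\infty,\qquad\sum_{k,\lambda,\lambda'}\varpi(k)^{-1}M(k,\lambda,\lambda')\lambda^{-s'}\lambda'^{s''}<\infty .
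\]
Consider the first sum, ignoring logarithms. When $\lambda\approx\lambda'$ the summand is $\ls\min\{k,1\}\lambda^{\ell+1/2-2s'}$. When $\lambda'\ll\lambda$ it is $\ls\lambda^{\ell-s'}+\lambda^{\ell+1/2-2s'}$. Both converge.

In the second sum, up to logarithms of $\lambda+\lambda'$, the summand is bounded by
\[
 \begin{cases}
 \log^{-2}(e+k^{-1})\,\lambda^{s''-s'-\frac12-\min\{\ell,0\}}&\text{if }\lambda\approx\lambda',\\
 \lambda^{s''-s'-\frac12-\ell}&\text{if }\lambda'\ll\lambda,\\
 \lambda'^{\,s''-\ell-1}+\lambda'^{\,s''-s'-\frac12-\ell}&\text{if }\lambda\ll\lambda'.
 \end{cases}
\]
These converge as well. The first line, for small $k$, is the only place where $m>0$ is needed.

Because the sums converge absolutely, the remaining claims need only be checked on a single dyadic piece. Continuity in time is then clear. For the limit in (i), we use \eqref{eq:tail} and \eqref{eq:d1} to reduce to free solutions, and then to Schwartz data. For these, the product is $O(t^{-3/2})$ in $L^2_x$, which is integrable.

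For (iii), each piece of the potential is bounded in $L^\infty_{t,x}$, so Lemma \ref{lem:energy} gives the bound $O(|J|)$. For the last claim we may assume by density that $\widehat g\in C_0^\infty(\R^3\setminus\{0\})$. If $J\subset[T,\infty)$, then (F3) and Lemmas \ref{lem:energy} and \ref{lem:cone} bound each piece by a constant times $\sum_{R\gtrsim T}R^{-1/16}\ls T^{-1/16}$.
\end{proof}

\subsection{Global solutions at low regularity}

\begin{theorem}\label{thm:gwp}
Let $0<s_0<\frac12$, $-\frac12<\ell_0\le s_0-\frac12$ and $g\in H^{\ell_0}_m$. There is $\epsilon_0>0$ such that \eqref{eq:fp} has a solution $u\in Y^{s_0}_+$ whenever $\|f\|_{H^{s_0}}\le\epsilon_0$. The solution depends real-analytically on $(f,g)$, and is unique among functions that belong to $Y^{s_0}$ on bounded time intervals. For small $g$, the constant $\epsilon_0$ is independent of $g$.
\end{theorem}
\begin{proof}
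Proposition \ref{prop:nl} applies with $s'=s''=s_0$ and $\ell=\ell_0$. By (iii) we can split $[0,\infty)$ into consecutive intervals $J_1,\dots,J_n$ such that each operator $L_j=L_g\ind_{J_j}$ has norm at most $\frac12$ on $Y^{s_0}_+$. If $g$ is small, then $n=1$ suffices. Causality gives $L_iL_j=0$ for $i<j$. Therefore
\[
 I-L_g=(I-L_1)(I-L_2)\cdots(I-L_n)
\]
has an inverse of norm at most $2^n$. For small $\epsilon_0$, the map
\[
 u\mapsto(I-L_g)^{-1}\big(\ind_{t\ge0}\,e^{it\Delta}f+\cN(u,u,u)\big)
\]
is a contraction on a ball of radius $O(2^n\epsilon_0)$. The equation \eqref{eq:fp} is a bounded real polynomial in $(f,g,u)$. Its derivative in $u$ at the solution is a small perturbation of $I-L_g$. So the analytic implicit function theorem applies.

Suppose that two solutions $u,u'$ agree on $[0,t_*]$, and let $J=(t_*,t_*+h]$. Subtract the equations and use (iii). This gives $\|\ind_J(u-u')\|_{Y^{s_0}}\le\frac12\|\ind_J(u-u')\|_{Y^{s_0}}$ for small $h$. Uniqueness follows by continuity in time.
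\end{proof}

\section{Persistence of Regularity}\label{sec:pers}

\begin{theorem}\label{thm:pers}
Let $(s,\ell)$ satisfy \eqref{eq:range}, let $0<s_0\le s$, and let $u\in Y^{s_0}_+$ solve \eqref{eq:fp} with $(f,g)\in H^s\times H^\ell_m$. Then $(e^{-it\Delta}u,e^{-it|\nabla|}V)$ is continuous on $[0,\infty)$ with values in $H^s\times H^\ell_m$, and converges there as $t\to\infty$. In the supremum norm it is the value of a bounded real polynomial map at $(f,g,u)\in H^s\times H^\ell_m\times Y^{s_0}_+$.
\end{theorem}
\begin{proof}
\textbf{Step 1: $s<\ell+1$, and the wave.} Suppose that $u\in Y^{s'}$ with $s'\ge s_0$. Apply Proposition \ref{prop:nl}(ii) to \eqref{eq:fp}, with $\min\{\ell,s'-\frac12\}$ in place of $\ell$. This gives $u\in Y^{s''}$ for all $s''\le s$ such that
\[
 s''<\ell+1,\qquad s''<s'+\min\{\tfrac12,\ell+\tfrac12,s_0\}.
\]
After finitely many steps we reach any $s'\le s$ with $s'<\ell+1$. By \eqref{eq:range} we may take $s'>\max\{\ell,\frac\ell2+\frac14\}$, and Proposition \ref{prop:nl}(i) then gives the claims about $V$. If $s<\ell+1$, then $u\in Y^s$ and we are done.

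\textbf{Step 2: $s=\ell+1$.} Take $s'<s$ so close to $s$ that $s'>\frac12$ and $s<s'+\frac12+\min\{\ell,0\}$. By Proposition \ref{prop:nl}(ii), all pieces of the Duhamel term sum in $Y^s$, except those of the form
\[
 H_\lambda(t)=\int_0^te^{-it'\Delta}P_\lambda\big(v_{\approx\lambda}u_{\ll}\big)dt',\qquad u_\ll=\sum_{\lambda'\le2^{-10}\lambda}u_{\lambda'} .
\]
Here $v_{\approx\lambda}$ is the part of $v=\Re V$ at frequencies $\approx\lambda$. Each $H_\lambda$ is continuous and converges in $L^2$, because $e^{it\Delta}H_\lambda\in Y$. It therefore suffices to show, for $\lambda\ge2^{20}$, that
\begin{equation}\label{eq:hl}
 \sup_t\|H_\lambda(t)\|_{L^2}\ls\lambda^{-1}\big(\|v_{\approx\lambda}\|_{L^\infty_tL^2_x}+\lambda^{-s'}\|u\|_{Y^{s'}}^2\big)\|u\|_{Y^{s'}} .
\end{equation}
Indeed, $\lambda^{\ell+1}$ times the right side is square summable by Step 1.

We pair $v_{\approx\lambda}u_\ll$ with $w=\ind_{[0,t]}(t')e^{it'\Delta}h$, where $h$ has frequency $\lambda$ and $\|h\|_{L^2}=1$. Extend $V$ to negative times as a free wave. Let $\mu=2^{-10}\lambda^2$. Split $v_{\approx\lambda}=v^{lo}+v^{hi}$ smoothly at temporal frequency $\mu$, and split $u_\ll$ and $w$ at modulation $\mu$. The term with three low factors vanishes, since $C_{\le\mu}w$ has temporal frequency at least $\lambda^2/5$. The other terms are bounded by
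\[
 \|v^{hi}\|_{L^2_{t,x}}\|u\|_{L^\infty_tL^3_x}\|w\|_{L^2_tL^6_x}
 +\|v^{lo}\|_{L^\infty_tL^2_x}\Big(\|C_{>\mu}u_\ll\|_{L^2_tL^3_x}\|w\|_{L^2_tL^6_x}+\|C_{\le\mu}u_\ll\|_{L^\infty_{t,x}}\|C_{>\mu}w\|_{L^1_tL^2_x}\Big).
\]
We have $\|w\|_{L^2_tL^6_x}\ls1$ and $\|C_{>\mu}w\|_{L^1_tL^2_x}\ls\lambda^{-2}$. Since $s'>\frac12$, Bernstein's inequality and \eqref{eq:mod} give
\[
 \|u\|_{L^\infty_tL^3_x}+\lambda\|C_{>\mu}u_\ll\|_{L^2_tL^3_x}+\lambda^{-1}\|C_{\le\mu}u_\ll\|_{L^\infty_{t,x}}\ls\|u\|_{Y^{s'}} .
\]
Finally, the wave equation and the $L^4_tL^3_x$ Strichartz estimate give
\[
 \|v^{hi}\|_{L^2_{t,x}}\ls\lambda^{-1}\|P_{\approx\lambda}|u|^2\|_{L^2_{t,x}}\ls\lambda^{-1}\sum_{\lambda'\gtrsim\lambda}\sum_{\lambda''\le\lambda'}\|u_{\lambda'}\|_{L^4_tL^3_x}\|u_{\lambda''}\|_{L^4_tL^6_x}\ls\lambda^{-1-s'}\|u\|_{Y^{s'}}^2 .
\]
This proves \eqref{eq:hl}. Each step substitutes $(f,g,u)$ into a bounded multilinear expression, which gives the last assertion.
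\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Decreasing $s_0$ only strengthens the statement, so assume $s_0<\frac12$. Let $\ell_0=\min\{\ell,s_0-\frac12\}$ and $g=g_0-ig_1\in H^\ell_m\subset H^{\ell_0}_m$. Theorem \ref{thm:gwp} provides $\epsilon_0$ and a unique solution on $[0,\infty)$, which is analytic in the data with values in $Y^{s_0}_+$. By Theorem \ref{thm:pers}, the pair $(u,V)$ is continuous and scatters in $H^s\times H^\ell_m$, and it depends analytically on the data in that topology.

The map $(u,V)(t)\mapsto(\ov u,\ov V)(-t)$ preserves \eqref{eq:Z1}, and preserves $Y^{s_0}$ up to an equivalent norm. So the same conclusions hold for $t\le0$. Since $(v,|\nabla|^{-1}\p_tv)=(\Re V,-\Im V)$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B} I.~Bejenaru, \emph{A new resolution space for nonlinear Schr\"odinger equations and applications}, arXiv:2606.13927.
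\bibitem{BBC} I.~Bejenaru, V.~Borges and T.~Chan, \emph{Transference theory for the trilinear restriction estimate and an application to the quadratic NLS in 3D}, arXiv:2610.22237.
\bibitem{BGHN} I.~Bejenaru, Z.~Guo, S.~Herr and K.~Nakanishi, \emph{Well-posedness and scattering for the Zakharov system in four dimensions}, Anal. PDE \textbf{8} (2015), 2029--2055.
\bibitem{BH} I.~Bejenaru and S.~Herr, \emph{Convolutions of singular measures and applications to the Zakharov system}, J. Funct. Anal. \textbf{261} (2011), 478--506.
\bibitem{BHHT} I.~Bejenaru, S.~Herr, J.~Holmer and D.~Tataru, \emph{On the 2D Zakharov system with $L^2$-Schr\"odinger data}, Nonlinearity \textbf{22} (2009), 1063--1089.
\bibitem{BCW} J.~Bennett, A.~Carbery and J.~Wright, \emph{A non-linear generalisation of the Loomis--Whitney inequality and applications}, Math. Res. Lett. \textbf{12} (2005), 443--457.
\bibitem{BC} J.~Bourgain and J.~Colliander, \emph{On wellposedness of the Zakharov system}, Internat. Math. Res. Notices (1996), 515--546.
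\bibitem{CHN} T.~Candy, S.~Herr and K.~Nakanishi, \emph{The Zakharov system in dimension $d\ge4$}, J. Eur. Math. Soc. \textbf{25} (2023), 3177--3228; arXiv:1912.05820.
\bibitem{CHN2} T.~Candy, S.~Herr and K.~Nakanishi, \emph{Global wellposedness for the energy-critical Zakharov system below the ground state}, Adv. Math. \textbf{384} (2021), 107746.
\bibitem{CN} T.~Candy and K.~Nakanishi, \emph{Scattering for the 4D Zakharov system below the ground state}, arXiv:2606.19634.
\bibitem{CW} Z.~Chen and S.~Wu, \emph{Local well-posedness for the Zakharov system in dimension $d=2,3$}, arXiv:2103.15347.
\bibitem{GTV} J.~Ginibre, Y.~Tsutsumi and G.~Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. \textbf{151} (1997), 384--436.
\bibitem{G} Z.~Guo, \emph{Sharp spherically averaged Strichartz estimates for the Schr\"odinger equation}, arXiv:1406.2525.
\bibitem{GLNW} Z.~Guo, S.~Lee, K.~Nakanishi and C.~Wang, \emph{Generalized Strichartz estimates and scattering for 3D Zakharov system}, Comm. Math. Phys. \textbf{331} (2014), 239--259.
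\bibitem{GN} Z.~Guo and K.~Nakanishi, \emph{Small energy scattering for the Zakharov system with radial symmetry}, Int. Math. Res. Not. (2014), 2327--2342.
\bibitem{GN2} Z.~Guo and K.~Nakanishi, \emph{Global dynamics above the ground state energy for the 3D Zakharov system}, arXiv:2608.14993.
\bibitem{HHK} M.~Hadac, S.~Herr and H.~Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 917--941.
\bibitem{HPS} Z.~Hani, F.~Pusateri and J.~Shatah, \emph{Scattering for the Zakharov system in 3 dimensions}, Comm. Math. Phys. \textbf{322} (2013), 731--753.
\bibitem{HTT} S.~Herr, D.~Tataru and N.~Tzvetkov, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\mathbb T^3)$}, Duke Math. J. \textbf{159} (2011), 329--349.
\bibitem{KT} M.~Keel and T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.
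\bibitem{KoT} H.~Koch and D.~Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. \textbf{58} (2005), 217--284.
\bibitem{MN} N.~Masmoudi and K.~Nakanishi, \emph{Uniqueness of solutions for Zakharov systems}, Funkcial. Ekvac. \textbf{52} (2009), 233--253.
\bibitem{PV} F.~Planchon and L.~Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.
\bibitem{S} A.~Sanwal, \emph{Local well-posedness for the Zakharov system in dimension $d\le3$}, arXiv:2103.09259.
\bibitem{St} E.~M.~Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.
\bibitem{TVV} T.~Tao, A.~Vargas and L.~Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. \textbf{11} (1998), 967--1000.
\bibitem{Z} V.~E.~Zakharov, \emph{Collapse of Langmuir waves}, Sov. Phys. JETP \textbf{35} (1972), 908--914.
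\end{thebibliography}
\end{document}
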